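\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm,algpseudocode}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\newtheorem{fact}{Fact}
\newtheorem{remark}{Remark}
\newcommand{\ve}{\varepsilon}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cube}{\{\pm1\}^n}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\op}{\mathrm{op}}
\newcommand{\im}{\mathrm{i}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cN}{\mathcal{N}}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\tr}{tr}

\title{Optimal Testing of Polynomial Threshold Functions\\ from Random Examples}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
How many random labeled examples are needed to decide whether a Boolean function of $n$ variables is the sign of a degree-$d$ polynomial, or is $\ve$-far from all such functions? For halfspaces in Gaussian space the answer is about $\sqrt n$. For $d\ge2$, to our knowledge, the best upper bound has been the $O(n^d/\ve)$ examples that suffice to learn the function.

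We determine the dependence on $n$ for all fixed $d\ge2$ and $\ve$. Our method resembles the strategy of Acharya, Daskalakis and Kamath for testing classes of distributions: learn only a coarse part of the unknown object, and handle the remainder with a $\chi^2$ statistic. It gives the following results, both on the uniform hypercube and in Gaussian space:
\begin{itemize}
\item Degree-$d$ polynomial threshold functions can be tested with $O_{d,\ve}(n^{d/2})$ random examples.
\item For arbitrary labels, the smallest logistic loss of a degree-$d$ polynomial of bounded norm can be estimated to any constant accuracy with $O(n^{d/2})$ examples. The same holds for a general family of convex losses.
\end{itemize}
A matching $\Omega(n^{d/2})$ lower bound shows that the tester is optimal in $n$. The main new ingredient is a structural result: the quality of the best polynomial fit is determined by a sketch of the Fourier coefficients that can be estimated from $O(n^{d/2})$ examples.
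\end{abstract}

\section{Introduction}

Fitting a model takes data, and the data is wasted if no model of the chosen kind describes it. It is therefore natural to ask whether the existence of a good model can be decided from far fewer observations than it takes to find one. For classifiers, this is the subject of \emph{sample-based}, or \emph{passive}, property testing~\cite{GGR98,KR00,BBBY12,GR16}. The tester sees what a learner would see, namely random labeled examples, and it cannot make queries.

We study this question for \emph{polynomial threshold functions} (PTFs). A degree-$d$ PTF is a function $\sign(p(x))$, where $p$ is a real polynomial of degree at most $d$ and $\sign(0)=1$. Let $\mu$ be the uniform distribution on $\cube$ or the standard Gaussian distribution on $\R^n$.

\begin{center}
\framebox{\begin{minipage}{13.5cm}
$\mathrm{PTF}(d,\ve)$: We receive independent examples $(x,f(x))$, where $x\sim\mu$ and $f$ is an unknown $\pm1$-valued function. How many are needed to tell whether $f$ is a degree-$d$ PTF, or disagrees with every degree-$d$ PTF on a set of measure at least $\ve$?
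\end{minipage}}
\end{center}

Earlier results are of three kinds. (i) For fixed $d$ the class has VC dimension $O(n^d)$, so it can be learned, and hence tested~\cite{GGR98}, with $O(n^d/\ve)$ examples. (ii) If the distribution of $x$ is arbitrary and unknown, testing is nearly as hard as learning~\cite{BFH21}; for halfspaces it has no advantage at all~\cite{CFHPS26}. (iii) For $d=1$ and constant $\ve$, Balcan, Blais, Blum and Yang~\cite{BBBY12} show that $\widetilde\Theta(\sqrt n)$ examples are necessary and sufficient in Gaussian space. Harms~\cite{Har19} extends their upper bound to rotation-invariant distributions.

The Gaussian tester in (iii), like the query tester of~\cite{MORS10}, rests on a fact special to halfspaces. Among functions with a given mean, halfspaces maximize the squared norm of the degree-one Hermite coefficients, so it is enough to estimate this weight. No such rule holds in higher degree. The balanced PTF $\sign(x_1x_2)$ has degree-two weight $4/\pi^2$, while the weight of $\sign(x_1x_2+x_3x_4+\cdots)$ tends to $2/\pi$. Randomly flipping about a tenth of the values of the second function makes it far from every PTF and gives it the weight of the first. A tester must therefore find out something about the \emph{shape} of the polynomial, although it cannot afford to learn it.

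\paragraph{Our Contributions} We show that, for fixed $d\ge2$ and $\ve\in(0,1/2)$, the sample complexity of $\mathrm{PTF}(d,\ve)$ is $\Theta(n^{d/2})$.
\begin{enumerate}
\item We give testers using $O_{d,\ve}(n^{d/2})$ examples on the hypercube (Theorem~\ref{thm:cube}) and in Gaussian space (Theorem~\ref{thm:gauss}). We know of no earlier $o(n^d)$ bound in either space, even for $d=2$.
\item Both testers come from an estimator for the quality of the best polynomial fit (Theorem~\ref{thm:est}), which makes no assumption on the labels.
\begin{enumerate}
\item One consequence is that the optimal loss of norm-constrained polynomial logistic regression can be estimated from $O(n^{d/2})$ examples (Corollary~\ref{cor:logistic}).
\item The analysis rests on a dimension-free structural result (Lemma~\ref{lem:structure}), which identifies a small part of the Fourier spectrum that determines the best fit.
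\end{enumerate}
\item In both spaces, every tester needs more than $\frac1{10}\binom nd^{1/2}$ examples once $n$ is large (Theorem~\ref{thm:lb}).
\end{enumerate}
We settle the dependence on $n$ only. The constant in the upper bound comes from a compactness argument and is not explicit in $d$ and $\ve$. Our testers also perform an exhaustive search, and we make no claim that they run in polynomial time.

Our strategy has a parallel in the work of Acharya, Daskalakis and Kamath~\cite{ADK15} on testing shape restrictions of distributions. They learn a coarse hypothesis, check it against the class without further samples, and measure what the hypothesis misses with an unbiased $\chi^2$ statistic. The statistic omits the part of the domain that would inflate its variance, and it costs only the square root of the dimension.

The connection to our problem is as follows. On the hypercube, a labeled example has density $1+yf(x)$ with respect to the uniform distribution on pairs $(x,y)$. Its $\chi^2$-distance from uniform is $\sum_S\hat f(S)^2$, and each Fourier level of this sum can be estimated at square-root cost. The two settings differ in an important way. In~\cite{ADK15}, a member of the class is close to the learned hypothesis. A PTF may instead have almost all of its low-degree weight in directions that cannot be learned. We prove that the unlearnable part behaves like a collection of independent Gaussians, so that only its size matters, and size is what a $\chi^2$ statistic measures.

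\paragraph{Related Work.} Kong and Valiant~\cite{KV18} estimate the performance of the best linear predictor from a sublinear number of examples; Theorem~\ref{thm:est} is a result of this kind for polynomials. Our completeness proof on the hypercube uses the robust Chow theorem of Diakonikolas and Kane~\cite{DK19}, with a duality argument related to~\cite{TTV09,DDFS14}. The loss used by the testers is the modified Huber loss~\cite{Zha04}.

The idea of writing a polynomial in terms of nearly independent, nearly Gaussian polynomials is due to De and Servedio~\cite{DS14}. Kane~\cite{Kan17} gives a related decomposition, and Herry, Malicet and Poly~\cite{HMP24} study the limiting distributions. The underlying central limit theorems go back to~\cite{NP05}, and to~\cite{NPR10} on the hypercube. We prove the versions that we need. What we add is the comparison of two functions with the same sketch, and an estimator for the sketch. That the short side of a very unbalanced matrix can be recovered more cheaply than the matrix itself is familiar from tensor completion~\cite{MS18}. Our lower bound extends the argument of~\cite{BBBY12} for $d=1$.

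\section{Preliminaries}

The degree $d\ge2$ is fixed throughout, and $n\ge d$. We write $\ip uv=\E_{x\sim\mu}[u(x)v(x)]$ and $\|u\|=\ip uu^{1/2}$. For matrices, $\|\cdot\|_{\op}$ and $\|\cdot\|_F$ are the operator and Frobenius norms.

\begin{definition}
An algorithm \emph{tests} degree-$d$ PTFs if it accepts every degree-$d$ PTF with probability at least $2/3$, and rejects with probability at least $2/3$ every $f$ such that $\Pr_{x\sim\mu}[f(x)\ne h(x)]\ge\ve$ for all degree-$d$ PTFs $h$.
\end{definition}

On the hypercube, $x^S=\prod_{i\in S}x_i$ and $\hat u(S)=\ip u{x^S}$. Let $P_k$ be the span of the $x^S$ with $|S|=k$, and let $P_{\le k}=P_0\oplus\dots\oplus P_k$. The projections of $u$ on these spaces are $u^{=k}$ and $u^{\le k}$. We identify a polynomial with its vector of coefficients.

\begin{definition}
The \emph{disjoint product} of $u$ and $v$ is
\[
u\circ v=\sum_{U\cap V=\emptyset}\hat u(U)\hat v(V)\,x^{U\cup V}.
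\]
\end{definition}
This product is commutative and associative. If $u\in P_k$ and $v\in P_l$, then $u\circ v=(uv)^{=k+l}$. A set of size at most $k$ can be split in at most $2^k$ ways. Hence, by Cauchy--Schwarz, any array $(a_{U,V})$ supported on $|U|+|V|\le k$ satisfies
\begin{equation}\label{eq:split}
\Big\|\sum_{U\cap V=\emptyset}a_{U,V}\,x^{U\cup V}\Big\|^2\le 2^k\sum_{U,V}a_{U,V}^2 .
\end{equation}

We use four published results.

\begin{fact}[Hypercontractivity, {\cite[Chapter 9]{OD14}}]\label{fact:hyper}
If $p\in P_{\le k}$ and $q\ge2$, then $\|p\|_q\le(q-1)^{k/2}\|p\|$. By H\"older's inequality, it follows that $\|A_1\cdots A_s\|\le(2s)^{k/2}\prod_i\|A_i\|$ whenever the degrees of the $A_i$ sum to at most $k$.
\end{fact}

\begin{fact}[Median of means, see~\cite{LM19}]\label{fact:mom}
There is an absolute constant $C_0$ with the following property. Let $\beta\in(0,1/2)$. Given $m\ge C_0\log(1/\beta)$ independent copies of a real random variable with variance at most $\sigma^2$, the median-of-means estimator is within $C_0\sigma\sqrt{\log(1/\beta)/m}$ of the mean with probability at least $1-\beta$.
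\end{fact}

\begin{fact}[{\cite[Theorem 1]{DK19}}]\label{fact:chow}
For every $\eta>0$ there is a $\kappa(\eta,d)>0$, independent of $n$, with the following property. If $f$ is a degree-$d$ PTF on $\cube$, and $s:\cube\to[-1,1]$ satisfies $\|(f-s)^{\le d}\|\le\kappa(\eta,d)$, then $\E|f-s|\le\eta$.
\end{fact}

\begin{fact}[\cite{CW01}]\label{fact:cw}
In Gaussian space, a polynomial $q$ of degree at most $d$ with $\|q\|=1$ satisfies $\Pr[|q(x)|\le t]\le C_1d\,t^{1/d}$ for all $t>0$, where $C_1$ is an absolute constant.
\end{fact}

\begin{definition}
Fix a radius $\rho>0$ and a convex $1$-Lipschitz function $\varphi:\R\to\R$. The \emph{best fit} of a function $g$ with values in $[-1,1]$ is
\[
\Phi(g)=\max\big\{\ip gp-\E\,\varphi(p(x))\;:\;\deg p\le d,\ \|p\|\le\rho\big\}.
\]
An \emph{example for $g$} is a pair $(x,y)$ with $x\sim\mu$, $y\in[-1,1]$ and $\E[y\mid x]=g(x)$.
\end{definition}

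\section{Overview}

For a suitable $\varphi$ and $\rho$, the value $\Phi(f)$ separates PTFs from functions that are far from them. We estimate this value in three steps.

\paragraph{Learning the coarse part.} A polynomial of degree at most $d/2$ has $O(n^{d/2})$ coefficients, and so a product of a few such polynomials has only $O(n^{d/2})$ parameters. We can afford to learn the correlation of $f$ with all these products simultaneously.

\paragraph{$\chi^2$-estimation of the remainder.} The other directions have the form $c\cdot B$, where $B$ has degree $j>d/2$ and $c$ has degree at most $d-j$. We do not try to learn $B$. For every $c$, we estimate only the squared norm of the linear form $B\mapsto\ip f{c\circ B}$. This is a $\chi^2$-type quantity in dimension $O(n^j)$, and it is needed uniformly over a space of dimension $O(n^{d-j})$. The cost is the geometric mean of the two dimensions, which is $O(n^{d/2})$ for every $j$. To keep the variance small, the statistic omits some directions $c$.

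\paragraph{Computation on the sketch.} The last step uses no examples. We find any function that agrees with our estimates, and compute its best fit. This function may be almost uncorrelated with $f$. Nevertheless, a polynomial that fits $f$ can be converted into one that fits it equally well, by rotating the high-degree factors $B$.

\section{A $\chi^2$ Estimator for the Best Polynomial Fit}\label{sec:est}

In this section $\mu$ is the uniform distribution on $\cube$.

\begin{theorem}\label{thm:est}
For all $d,\rho,\varphi$ and $\eta>0$, there is a constant $K$ with the following property. For every $n$, there is an algorithm that takes $2\lceil Kn^{d/2}\rceil$ examples for an unknown $g:\cube\to[-1,1]$ and, with probability at least $9/10$, outputs a number within $\eta$ of $\Phi(g)$.
\end{theorem}

We first define the sketch. Let $\Lambda$ be the set of all products $A_1\cdots A_d$ in which
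\[
A_i\in P_{\le k_i},\qquad \|A_i\|\le1,\qquad 0\le k_i\le d/2,\qquad k_1+\dots+k_d\le d.
\]
Call an integer $j$ \emph{high} if $d/2<j\le d$. For high $j$, define the linear map $T_j(g):P_{\le d-j}\to P_j$ by
\[
\ip{T_j(g)\,c}{B}=\ip g{c\circ B}\qquad(c\in P_{\le d-j},\ B\in P_j).
\]
Its $(S,V)$ entry is $\hat g(S\cup V)$ if $S\cap V=\emptyset$, and $0$ otherwise. In particular $\|T_j(g)\|_F^2\le2^d$. Let $G_j(g)=T_j(g)^\top T_j(g)$.

\begin{definition}
The \emph{sketch distance} between $g$ and $g'$ is
\[
\Delta(g,g')=\max\Big\{\sup_{\ell\in\Lambda}|\ip{g-g'}{\ell}|,\ \max_{j\text{ high}}\|G_j(g)-G_j(g')\|_{\op}\Big\}.
\]
\end{definition}

Given $\delta>0$, let $\Lambda_0\subseteq\Lambda$ be a smallest $(\delta/4)$-net of $\Lambda$ in $\|\cdot\|$. Let $N_j=\dim P_{\le d-j}$, and let $\cN_j$ be a $(1/4)$-net of the unit sphere of $P_{\le d-j}$ with at most $9^{N_j}$ points. For an example $(x,y)$, let $Z_j(x,y)$ be the matrix whose $(S,V)$ entry is $y\,x^{S\cup V}$ if $S\cap V=\emptyset$, and $0$ otherwise. Its expectation is $T_j(g)$.

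\begin{algorithm}[h]
\caption{Estimating the best fit}\label{alg:main}
\begin{algorithmic}[1]
\State \textbf{Input:} $\delta$, $K$, and two independent batches of $m=\lceil Kn^{d/2}\rceil$ examples.
\For{each high $j$}
\State $\widehat T_j\gets$ the average of $Z_j(x,y)$ over the first batch
\State $\tau_j\gets K^{1/4}\big(1+\sqrt{n^j/m}\big)$
\State $\Pi_j\gets$ the projection on the eigenspaces of $\widehat T_j^\top\widehat T_j$ with eigenvalue at most $\tau_j^2$
\State $b_{j,c}\gets$ the median of means of $y\cdot(c\circ\widehat T_j\Pi_jc)(x)$ over the second batch, for each $c\in\cN_j$
\EndFor
\State $a_\ell\gets$ the median of means of $y\,\ell(x)$ over the second batch, for each $\ell\in\Lambda_0$
\State Find any \emph{consistent} $g':\cube\to[-1,1]$, meaning that for all $\ell\in\Lambda_0$, high $j$ and $c\in\cN_j$,
\Statex \hspace{3em}$|\ip{g'}{\ell}-a_\ell|\le\delta/4\quad$ and $\quad|c^\top G_j(g')c-b_{j,c}|\le\delta/4$.
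\State \Return $\Phi(g')$, or $0$ if no consistent function exists
\end{algorithmic}
\end{algorithm}

Two lemmas give the correctness of Algorithm~\ref{alg:main}. The first, proved in Section~\ref{app:stat}, says that the estimates are accurate. That section also specifies the confidence levels of the medians. The second, proved in Section~\ref{app:structure}, says that the estimates are all we need.

\begin{lemma}\label{lem:stat}
If $K$ is large enough in terms of $d$ and $\delta$, then $g$ itself is consistent with probability at least $9/10$.
\end{lemma}

\begin{lemma}\label{lem:structure}
For all $d,\rho,\varphi$ and $\eta>0$, there is a $\delta>0$ with the following property. For every $n$ and all $g,g':\cube\to[-1,1]$, if $\Delta(g,g')\le\delta$ then $|\Phi(g)-\Phi(g')|\le\eta$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:est}]
Take $\delta$ from Lemma~\ref{lem:structure}, and then $K$ from Lemma~\ref{lem:stat}. Suppose that $g$ is consistent, so that the algorithm finds some consistent $g'$. Then $|\ip{g-g'}{\ell}|\le\delta/2$ on $\Lambda_0$. Since $\|g-g'\|\le2$, this extends to the bound $\delta$ on all of $\Lambda$. Similarly, $|c^\top(G_j(g)-G_j(g'))c|\le\delta/2$ on $\cN_j$. The operator norm of a symmetric matrix is at most twice the largest absolute value of its quadratic form on a $(1/4)$-net. Hence $\Delta(g,g')\le\delta$, and Lemma~\ref{lem:structure} applies.
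\end{proof}

For $y\in\{\pm1\}$, we have $\log(1+e^{-yt})=-\frac12(yt-\varphi(t))$ with $\varphi(t)=2\log(2\cosh(t/2))$. This $\varphi$ is convex and $1$-Lipschitz, so we obtain the following.

\begin{corollary}\label{cor:logistic}
Let $y\in\{\pm1\}$ have an arbitrary conditional distribution given $x$. The minimum of $\E\log(1+e^{-yp(x)})$ over $\deg p\le d$ and $\|p\|\le\rho$ can be estimated to within $\eta$, with probability at least $9/10$, from $O_{d,\rho,\eta}(n^{d/2})$ examples.
\end{corollary}

\section{Testing Threshold Functions on the Hypercube}\label{sec:cube}

\begin{theorem}\label{thm:cube}
For every $d\ge2$ and $\ve>0$, degree-$d$ PTFs on $\cube$ can be tested with $O_{d,\ve}(n^{d/2})$ random examples.
\end{theorem}

In this section and the next, the testers use the function
\[
\varphi(t)=\max_{|s|\le1}\big(st-s^2/2\big)=
\begin{cases}t^2/2&\text{if }|t|\le1,\\ |t|-1/2&\text{otherwise.}\end{cases}
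\]
Let $\psi(u)=1/2-u+\varphi(u)$. This equals $0$ for $u\ge1$, $(1-u)^2/2$ for $|u|\le1$, and $2|u|$ for $u\le-1$. Since $\varphi$ is even, every $\pm1$-valued $f$ satisfies
\begin{equation}\label{eq:loss}
\tfrac12-\Phi(f)=\min\big\{\E\,\psi(f(x)p(x)):\ \deg p\le d,\ \|p\|\le\rho\big\}.
\end{equation}

\begin{lemma}\label{lem:gap}
In either space, there is a radius $\rho=\rho(d,\ve)$ such that:
\begin{itemize}
\item If $f$ is a degree-$d$ PTF, then $\Phi(f)\ge1/2-\ve/8$.
\item If $f$ is $\ve$-far from every degree-$d$ PTF, then $\Phi(f)\le1/2-\ve/2$.
\end{itemize}
\end{lemma}
\begin{proof}
We have $\psi\ge0$ everywhere and $\psi\ge1/2$ on $(-\infty,0]$. Thus $\E\psi(fp)\ge\frac12\Pr[f\ne\sign p]$, and the second item follows from~\eqref{eq:loss} for every $\rho$.

For the first item on the hypercube, let $\kappa=\kappa(\ve/8,d)$ be as in Fact~\ref{fact:chow}, and set $\rho=1/(2\kappa)$. Let $s$ range over functions $\cube\to[-1,1]$. The expression $\ip{f-s}p+\|s\|^2/2$ is linear in $p$ and convex in $s$, so the minimax theorem gives
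\[
\Phi(f)=\max_p\min_s\Big(\ip{f-s}p+\tfrac12\|s\|^2\Big)
=\min_s\Big(\rho\,\|(f-s)^{\le d}\|+\tfrac12\|s\|^2\Big).
\]
If $\|(f-s)^{\le d}\|>\kappa$, the first term exceeds $1/2$. Otherwise $\E|f-s|\le\ve/8$. As $1-s^2\le2|f-s|$ pointwise, the second term is then at least $1/2-\ve/8$.

In Gaussian space, write $f=\sign q$ with $\|q\|=1$, and take $p=\rho q$. Then $\E\psi(fp)\le\frac12\Pr[|q|\le1/\rho]$. By Fact~\ref{fact:cw}, this is at most $\ve/8$ when $\rho$ is large enough.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cube}]
Use Theorem~\ref{thm:est} to estimate $\Phi(f)$ to within $\ve/8$, and accept if the estimate is at least $1/2-\ve/3$. By Lemma~\ref{lem:gap}, an accurate estimate is at least $1/2-\ve/4$ for a PTF, and at most $1/2-3\ve/8$ for an $\ve$-far function.
\end{proof}

\begin{remark}
Since $|\Phi(f)-\Phi(f')|\le\rho\|f-f'\|$, the same tester accepts every function within distance $(\ve/48\rho)^2$ of a PTF. It therefore tolerates a small constant rate of adversarial errors in $f$.
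\end{remark}

\section{Testing Threshold Functions in Gaussian Space}

\begin{theorem}\label{thm:gauss}
For every $d\ge2$ and $\ve>0$, degree-$d$ PTFs in $n$-dimensional Gaussian space can be tested with $O_{d,\ve}(n^{d/2})$ random examples. Theorem~\ref{thm:est} and Corollary~\ref{cor:logistic} also hold in Gaussian space.
\end{theorem}

We replace each Gaussian coordinate by a block of bits. It matters that the block length does not depend on $n$. The following lemma is proved in Section~\ref{app:gauss}.

\begin{lemma}\label{lem:reduction}
For all $d,\rho,\varphi$ and $\eta>0$, there is an integer $k$ with the following property. For every $n$, there is a randomized map from $x\in\R^n$ to $z\in\{\pm1\}^{nk}$ that sends the Gaussian distribution to the uniform distribution. If $(x,y)$ is an example for $g$, then the function $\tilde g(z)=\E[y\mid z]$ satisfies $|\Phi(\tilde g)-\Phi(g)|\le\eta$.
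\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:gauss}]
The pairs $(z,y)$ are examples for $\tilde g$. By Theorem~\ref{thm:est}, $O((nk)^{d/2})$ of them suffice to estimate $\Phi(\tilde g)$ to within $\eta$, and hence $\Phi(g)$ to within $2\eta$. The tester then follows from Lemma~\ref{lem:gap}, exactly as on the hypercube.
\end{proof}

\section{Lower Bounds}

\begin{theorem}\label{thm:lb}
Fix $d\ge2$ and $\ve\in(0,1/2)$. For all large enough $n$, every tester for degree-$d$ PTFs, on the hypercube or in Gaussian space, uses more than $\frac1{10}\binom nd^{1/2}$ examples.
\end{theorem}

We compare two random functions. The first is $\sign\big(\sum_{|S|=d}\gamma_Sx^S\big)$, where the $\gamma_S$ are independent standard Gaussians. The second is $F(\sign x_1,\dots,\sign x_n)$, where $F:\cube\to\{\pm1\}$ is uniformly random. The first is always a PTF, and the second is $\ve$-far from all PTFs with high probability. In Section~\ref{app:lb} we show that, on a small sample, both produce labels that look like fair coin flips.

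\appendix

\section{Analysis of the Statistics}\label{app:stat}

We prove Lemma~\ref{lem:stat}. Here $C$ denotes a constant that depends only on $d$ and may change from line to line. We assume $K\ge1$.

\paragraph{The coarse part.} For $k\le d/2$, the space $P_{\le k}$ has dimension at most $(d+1)n^{d/2}$. Its unit ball therefore has a $\zeta$-net with at most $(3/\zeta)^{(d+1)n^{d/2}}$ points, for any $\zeta\in(0,1)$. By Fact~\ref{fact:hyper}, replacing the factors of $\ell\in\Lambda$ one at a time by nearest net points moves $\ell$ by at most $d(2d)^{d/2}\zeta$. Hence $\log|\Lambda_0|=O_{d,\delta}(n^{d/2})$.

The variable $y\,\ell(x)$ has mean $\ip g\ell$ and second moment at most $(2d)^d$. Apply Fact~\ref{fact:mom} with $\beta=1/(100|\Lambda_0|)$. For large $K$, with probability at least $99/100$, every $a_\ell$ is within $\delta/4$ of $\ip g\ell$.

\paragraph{The first batch.} Fix a high $j$ and drop it from the notation. Write $T=T_j(g)$, $G=T^\top T$, $N=N_j$ and $\Xi=\widehat T-T$. Since $N\le(d+1)n^{d-j}$ and $d-j<d/2$,
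\begin{equation}\label{eq:dims}
N/m\le C/K\qquad\text{and}\qquad n^jN/m^2\le C/K^2 .
\end{equation}
For fixed $c\in P_{\le d-j}$ and $B\in P_j$, we have $\ip{Z(x,y)c}B=y\,(c\circ B)(x)$. By~\eqref{eq:split},
\[
\E\ip{\Xi c}B^2\le2^d\|c\|^2\|B\|^2/m .
\]
Sum this first over monomials $c$ and columns $B$ of $T$, and then over rows $c$ of $T$ and monomials $B$. Using $\|T\|_F^2\le2^d$, we get
\[
\E\|T^\top\Xi\|_F^2\le4^dN/m\qquad\text{and}\qquad\E\|\Xi T^\top\|_F^2\le4^dn^j/m .
\]
By Markov's inequality and~\eqref{eq:dims}, with probability at least $1-2/(100d)$,
\begin{equation}\label{eq:batch}
\|T^\top\Xi\|_F\le CK^{-1/2}\qquad\text{and}\qquad\|\Xi T^\top\|_F\le C\sqrt{n^j/m}.
\end{equation}
Condition on a first batch that satisfies~\eqref{eq:batch}.

\paragraph{The omitted directions carry little signal.} By the definition of $\Pi$, we have $\|\widehat T\Pi\|_{\op}\le\tau$ and $I-\Pi\preceq\widehat T^\top\widehat T/\tau^2$. The second relation gives
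\[
\|T(I-\Pi)\|_F\le\frac{\|\widehat TT^\top\|_F}{\tau}\le\frac{2^d+\|\Xi T^\top\|_F}{\tau}\le CK^{-1/4}.
\]
For a unit vector $c$, put $B_c=\widehat T\Pi c$. Then
\[
\ip{Tc}{B_c}=c^\top Gc-\ip{Tc}{T(I-\Pi)c}+c^\top T^\top\Xi\,\Pi c .
\]
It follows that $|\ip{Tc}{B_c}-c^\top Gc|\le CK^{-1/4}$ for all unit vectors $c$.

\paragraph{The second batch.} The variable $y\,(c\circ B_c)(x)$ has mean $\ip{Tc}{B_c}$. By~\eqref{eq:split}, its second moment is at most $2^d\|B_c\|^2\le2^d\tau^2$. Apply Fact~\ref{fact:mom} with $\beta=9^{-N}/(100d)$, which~\eqref{eq:dims} permits when $K$ is large. With probability at least $1-1/(100d)$, every $c\in\cN_j$ satisfies
\[
|b_{j,c}-\ip{Tc}{B_c}|\le C\tau\sqrt{\frac Nm}
=CK^{1/4}\Big(\sqrt{\frac Nm}+\frac{\sqrt{n^jN}}m\Big)\le CK^{-1/4}.
\]
Thus $|b_{j,c}-c^\top Gc|\le CK^{-1/4}\le\delta/4$ for large $K$. There are at most $d$ high values of $j$, so the total failure probability is at most $4/100$. \qed

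\section{Details on the Structural Lemma}\label{app:structure}

Suppose that Lemma~\ref{lem:structure} fails for some $\eta>0$. Then for $t=1,2,\dots$ there are functions $g_t,g_t':\{\pm1\}^{n_t}\to[-1,1]$ such that
\begin{equation}\label{eq:counter}
\Delta(g_t,g_t')\to0\qquad\text{and}\qquad\Phi(g_t)\ge\Phi(g'_t)+\eta .
\end{equation}
We pass to a limit in which the two sketches are equal, and derive a contradiction.

\subsection{The Limit Space}

Fix a nonprincipal ultrafilter on the positive integers. All limits in $t$ are taken along it. Let $H_k$ be the ultraproduct of the spaces $P_k$. Its elements are norm-bounded sequences $u=(u_t)$, with $u_t\in P_k$ in $n_t$ variables, and two sequences are identified if $\lim\|u_t-v_t\|=0$. It is a Hilbert space with inner product $\ip uv=\lim\ip{u_t}{v_t}$. Let $H_{\le k}$ be the orthogonal sum of $H_0,\dots,H_k$.

The products $uv$ and $u\circ v$ are defined termwise. By Fact~\ref{fact:hyper} and~\eqref{eq:split}, they are well-defined continuous bilinear maps $H_{\le k}\times H_{\le l}\to H_{\le k+l}$.

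For a finite tuple $(u^1,\dots,u^s)$ of elements, the laws of $(u^1_t(x),\dots,u^s_t(x))$ are tight. We call their weak limit the \emph{law} of the tuple. All moments converge as well, by Fact~\ref{fact:hyper}. In particular, $\|p\|$ and $\E\varphi(p):=\lim\E\varphi(p_t)$ depend only on the law of $p$. The second quantity is $1$-Lipschitz in $p$.

\begin{definition}
An element is \emph{low} if it lies in $H_{\le\lfloor d/2\rfloor}$. For high $j$, let $Q_j$ be the orthogonal complement in $H_j$ of all products $v\circ w$ with $v\in H_{j-r}$, $w\in H_r$ and $0<r<j$.
\end{definition}

For $A\in P_k$ and $r\le k$, let $M_r(A)$ be the matrix with rows indexed by sets $U$ of size $k-r$ and columns indexed by sets $W$ of size $r$. Its entry is $\hat A(U\cup W)$ if $U\cap W=\emptyset$, and $0$ otherwise. Then $v^\top M_r(A)w=\ip A{v\circ w}$ and $\|M_r(A)\|_F^2\le2^k\|A\|^2$. Taking $v_t$ and $w_t$ to be top singular vectors shows that every $B\in Q_j$ satisfies
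\begin{equation}\label{eq:flat}
\lim\|M_r(B_t)\|_{\op}=0\qquad(0<r<j).
\end{equation}
Let $\partial_ih$ be half the difference between the values of $h$ at $x_i=1$ and at $x_i=-1$. The coefficients of $\partial_iB_t$ form a column of $M_1(B_t)$. Since $j\ge2$, we may take $r=1$ in~\eqref{eq:flat}, which gives
\begin{equation}\label{eq:inf}
\lim\max_i\|\partial_iB_t\|=0 .
\end{equation}

\subsection{The Spaces $Q_j$ Are Gaussian}

Write $\Gamma(u,v)=\sum_i\partial_iu\cdot\partial_iv$, defined termwise for sequences.

\begin{lemma}\label{lem:product}
Let $B\in Q_j$. If $A\in H_{\le j-1}$, then $AB=A\circ B$ and $\Gamma(B,A)=0$. Moreover, $\Gamma(B,B)$ is the constant $j\|B\|^2$.
\end{lemma}
\begin{proof}
For polynomials $B\in P_j$ and $A\in P_k$, define
\[
[B,A]_r=\sum_{|S\cap S'|=r}\hat B(S)\hat A(S')\,x^{S\triangle S'} .
\]
Then $AB=\sum_r[B,A]_r$, $A\circ B=[B,A]_0$ and $\Gamma(B,A)=\sum_rr[B,A]_r$. The term $[B,A]_r$ is zero for $r>\min(j,k)$. For the other $r$, writing $W=S\cap S'$ shows that
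\[
[B,A]_r=\sum_{U\cap V=\emptyset}\big(M_r(B)M_r(A)^\top\big)_{U,V}\,x^{U\cup V}.
\]
By~\eqref{eq:split}, its norm is at most $2^{(j+k)/2}\|M_r(B)\|_{\op}\|M_r(A)\|_F$. By~\eqref{eq:flat}, all terms with $0<r<j$ therefore vanish in the limit. If $k<j$, only the term $r=0$ remains. If $A=B$, there is also the term $[B,B]_j=\|B\|^2$.
\end{proof}

\begin{lemma}\label{lem:clt}
Let $A^1,\dots,A^s$ be low, and let each of $B^1,\dots,B^r$ lie in some $Q_j$. Under the law of this tuple, $(B^1,\dots,B^r)$ is a centered Gaussian vector with covariances $\ip{B^a}{B^b}$, and it is independent of $(A^1,\dots,A^s)$.
\end{lemma}
\begin{proof}
We compute the joint characteristic function. By linearity, it is enough to consider one low element $A$ and one element $B^{(j)}\in Q_j$ for each high $j$. For real numbers $\theta_j$, let
\[
Y=A+\sum_j\theta_jB^{(j)}\qquad\text{and}\qquad F(\theta)=\lim\E\,e^{\im Y_t}.
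\]
Fix $j$ and write $B=B^{(j)}$. Since moments converge, $\partial F/\partial\theta_j=\im\lim\E[B_te^{\im Y_t}]$.

As $B_t$ is homogeneous of degree $j$, Plancherel's identity gives $j\,\E[B_th]=\sum_i\E[\partial_iB_t\cdot\partial_ih]$ for every function $h$. Flipping $x_i$ changes $Y_t$ by $\pm2\partial_iY_t$. Taylor's theorem therefore gives $|\partial_ie^{\im Y_t}-\im e^{\im Y_t}\partial_iY_t|\le(\partial_iY_t)^2$. Together with Fact~\ref{fact:hyper}, these yield
\[
\Big|\,j\,\E[B_te^{\im Y_t}]-\im\,\E[\Gamma(B_t,Y_t)e^{\im Y_t}]\Big|
\le\sum_i\|\partial_iB_t\|\,\|\partial_iY_t\|_4^2
\le3^dd\,\|Y_t\|^2\max_i\|\partial_iB_t\| .
\]
The right side tends to $0$ by~\eqref{eq:inf}.

By Lemma~\ref{lem:product} and the symmetry of $\Gamma$, we have $\Gamma(B,A)=0$ and $\Gamma(B,B^{(j')})=0$ for $j'\ne j$. Hence $\Gamma(B,Y)$ is the constant $j\theta_j\|B\|^2$, and $\partial F/\partial\theta_j=-\theta_j\|B^{(j)}\|^2F$. Solving these equations gives
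\[
F(\theta)=F(0)\exp\Big(-\frac12\sum_j\theta_j^2\|B^{(j)}\|^2\Big),
\]
which is the required characteristic function.
\end{proof}

\subsection{An Orthogonal Decomposition}

For $k\le d$, let $L_k$ be the closed span of the products $A_1\cdots A_s$ in which $A_i\in H_{\le k_i}$, each $k_i\le d/2$, and $\sum_ik_i\le k$. For high $j\le k$, let $\cW_{j,k}$ be the closed span of the products $cB$ with $c\in H_{\le k-j}$ and $B\in Q_j$. Such a factor $c$ is low, because $k-j<d/2$.

\begin{lemma}\label{lem:decomp}
For every $k\le d$, the following hold.
\begin{enumerate}
\item If $c,c'$ are low and $B,B'\in Q_j$, then $\ip{cB}{c'B'}=\ip c{c'}\ip B{B'}$.
\item $H_{\le k}$ is the orthogonal sum of $L_k$ and the spaces $\cW_{j,k}$ for high $j\le k$.
\item If $\ell\in L_k$, then every homogeneous part of $\ell$ lies in $L_k$.
\end{enumerate}
\end{lemma}
\begin{proof}
The first item and the orthogonality in the second follow from Lemma~\ref{lem:clt}.

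We show that the spaces span $H_{\le k}$ by induction on $k$. For $k\le d/2$ we have $L_k=H_{\le k}$. Now let $k$ be high. The sum of the spaces is closed. It contains $H_{\le k-1}$ by induction, and it contains $Q_k=\cW_{k,k}$. By the definition of $Q_k$, it remains to show that it contains $v\circ w$ for $v\in H_r$ and $w\in H_{k-r}$ with $0<r\le k/2$. Since $v\circ w-vw\in H_{\le k-1}$, we may consider $vw$ instead. By induction, $w$ lies in the sum of $L_{k-r}$ and the spaces $\cW_{j,k-r}$. The element $v$ is low, so multiplication by $v$ maps $L_{k-r}$ into $L_k$, and maps $\cW_{j,k-r}$ into $\cW_{j,k}$.

For the third item, Lemma~\ref{lem:product} shows that $cB=c\circ B$ is homogeneous whenever $c$ is. Thus $L_k$ is the orthogonal complement in $H_{\le k}$ of a set of homogeneous elements.
\end{proof}

\subsection{Comparing the Two Functions}

Let $g=(g_t^{\le d})$ and $g'=(g_t'^{\,\le d})$, which are elements of $H_{\le d}$. Let $T_j,T'_j:H_{\le d-j}\to H_j$ be the bounded operators that apply $T_j(g_t)$ and $T_j(g_t')$ termwise. Thus $\ip{T_jc}u=\ip g{c\circ u}$ for $u\in H_j$, and likewise for $T_j'$.

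Each product in the definition of $L_d$ is a scalar multiple of a sequence of members of $\Lambda$. Hence $\Delta(g_t,g_t')\to0$ implies
\begin{align}
\ip g\ell&=\ip{g'}\ell&&\text{for all }\ell\in L_d,\label{eq:low}\\
\|T_jc\|&=\|T'_jc\|&&\text{for all high }j\text{ and all }c\in H_{\le d-j}.\label{eq:gram}
\end{align}
Let $X_jc$ and $X'_jc$ be the projections of $T_jc$ and $T_j'c$ on $Q_j$. By Lemma~\ref{lem:product},
\begin{equation}\label{eq:X}
\ip{X_jc}B=\ip g{cB}\quad\text{and}\quad\ip{X'_jc}B=\ip{g'}{cB}\qquad(B\in Q_j).
\end{equation}
The sketch does not record these projections. The next lemma shows that it nevertheless determines their lengths.

\begin{lemma}\label{lem:norms}
For every high $j$ and every $c\in H_{\le d-j}$, we have $\|X_jc\|=\|X_j'c\|$.
\end{lemma}
\begin{proof}
We use induction on $j$, starting from the smallest high value. Decompose $T_jc$ and $T'_jc$ by Lemma~\ref{lem:decomp} with $k=j$.

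First consider $L_j$. For $\ell\in L_j$, we have $\ip{T_jc}\ell=\ip g{c\circ\ell^{=j}}$, and $\ell^{=j}\in L_j$ by Lemma~\ref{lem:decomp}. For each $r\le d-j$, the element $c^{=r}\circ\ell^{=j}$ is a homogeneous part of $c^{=r}\ell^{=j}\in L_d$. Hence $c\circ\ell^{=j}\in L_d$. By~\eqref{eq:low}, the elements $T_jc$ and $T_j'c$ have the same projection on $L_j$.

Next consider $\cW_{i,j}$ for a high $i<j$. Choose an orthonormal basis of $H_{\le j-i}$ consisting of homogeneous elements $e$. By the first item of Lemma~\ref{lem:decomp}, $\cW_{i,j}$ is the orthogonal sum of the spaces $eQ_i$, and $B\mapsto eB$ is an isometry on $Q_i$. Since $T_jc$ is homogeneous of degree $j$, only the elements $e$ of degree $j-i$ contribute to its projection. For such an $e$ and $B\in Q_i$,
\[
\ip{T_jc}{eB}=\ip g{c\circ e\circ B}=\ip{X_i(c\circ e)}B ,
\]
where $c\circ e\in H_{\le d-i}$. The projection of $T_jc$ on $\cW_{i,j}$ thus has squared norm $\sum_e\|X_i(c\circ e)\|^2$. By induction, the projection of $T'_jc$ has the same squared norm.

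The only remaining summand is $\cW_{j,j}=Q_j$. The lemma now follows from~\eqref{eq:gram} and the Pythagorean theorem.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:structure}]
Let $p_t$ attain $\Phi(g_t)$. The sequence $(p_t)$ is an element of $H_{\le d}$ of norm at most $\rho$. The functional $p\mapsto\ip gp-\E\varphi(p)$ is continuous. By Lemma~\ref{lem:decomp}, we can shrink $(p_t)$ slightly and approximate it by a finite sum
\[
p=\ell+\sum_{j\text{ high}}\sum_ac_{j,a}B_{j,a}
\]
such that
\[
\|p\|<\rho\qquad\text{and}\qquad\ip gp-\E\varphi(p)\ge\lim\Phi(g_t)-\eta/2 .
\]
Here $\ell\in L_d$ is a polynomial in finitely many low elements, $c_{j,a}\in H_{\le d-j}$, and $B_{j,a}\in Q_j$.

By Lemma~\ref{lem:norms}, the rule $X_jc\mapsto X'_jc$, for $c$ in the span of the $c_{j,a}$, is a well-defined linear isometry between two finite-dimensional subspaces of $Q_j$. Extend it to an orthogonal map of the sum of these subspaces, and then by the identity to an orthogonal map $O_j$ of $Q_j$. Define
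\[
p'=\ell+\sum_{j\text{ high}}\sum_ac_{j,a}\cdot O_jB_{j,a}.
\]
By~\eqref{eq:low} and~\eqref{eq:X},
\[
\ip{g'}{p'}=\ip g\ell+\sum_{j,a}\ip{O_jX_jc_{j,a}}{O_jB_{j,a}}=\ip gp .
\]
By Lemma~\ref{lem:clt}, the families $(B_{j,a})$ and $(O_jB_{j,a})$ are centered Gaussian with the same covariances. Each is independent of the low elements that occur in $p$. Hence $p'$ and $p$ have the same law, so $\E\varphi(p')=\E\varphi(p)$ and $\|p'\|<\rho$. In particular, $\|p'_t\|\le\rho$ for a set of $t$ in the ultrafilter. Therefore
\[
\lim\Phi(g'_t)\ge\ip{g'}{p'}-\E\varphi(p')\ge\lim\Phi(g_t)-\eta/2,
\]
which contradicts~\eqref{eq:counter}.
\end{proof}

\section{Details on Testing in Gaussian Space}\label{app:gauss}

We prove Lemma~\ref{lem:reduction}.

\paragraph{One coordinate.} Let $k\ge d$. Given a standard Gaussian $\xi$, let $\sigma$ be the nondecreasing function of $\xi$ that has the law of a sum of $k$ random signs divided by $\sqrt k$. Choose $w\in\{\pm1\}^k$ uniformly among the strings with sum $\sigma\sqrt k$. Then $w$ is uniform on $\{\pm1\}^k$. As $k\to\infty$, the central limit theorem gives $\sigma\to\xi$ almost surely. The moments of $\sigma$ are bounded uniformly in $k$, so the convergence also holds in every $L^q$ with $q<\infty$.

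Let $h_b$ be the orthonormal Hermite polynomials, and let $e_b(w)=\binom kb^{-1/2}\sum_{|S|=b}w^S$. We have $e_0=1$, $e_1=\sigma$, and
\[
\sigma e_b=\sqrt{(b+1)(1-b/k)}\;e_{b+1}+\sqrt{b\,(1-(b-1)/k)}\;e_{b-1}.
\]
This tends to the recurrence for $h_b$, so $e_b(w)\to h_b(\xi)$ in $L^2$. Hence the matrix $\mathsf C=\big(\E[h_a(\xi)e_b(w)]\big)_{1\le a,b\le d}$ tends to the identity. Put $\omega=(1+\|\mathsf C-I\|_{\op})^d-1$, which tends to $0$ as $k\to\infty$.

\paragraph{All coordinates.} Apply this map independently to each $x_i$, obtaining $z=(z_1,\dots,z_n)$. Define a linear map $J$ by
\[
\prod_ih_{\alpha_i}(x_i)\ \mapsto\ \prod_ie_{\alpha_i}(z_i)\qquad\Big(\sum_i\alpha_i\le d\Big).
\]
It is an isometry from the polynomials of degree at most $d$ in Gaussian space onto the polynomials of degree at most $d$ in $z$ that are symmetric within each block.

Consider the quadratic form $\E[p(x)\,(Jp)(z)]$ in the Hermite coefficients of $p$. Multi-indices with different supports do not interact, because $h_b$ and $e_b$ have mean zero for $b\ge1$. On the multi-indices with a given support of size $s\le d$, the form is given by a principal submatrix of $\mathsf C^{\otimes s}$. This submatrix is within $\omega$ of the identity in operator norm. Consequently, for every $n$,
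\[
\E\big(p(x)-(Jp)(z)\big)^2\le2\omega\|p\|^2 .
\]

Given its block sums, $z$ is independent of $(x,y)$. So $\tilde g$ is symmetric within each block. Averaging a polynomial over permutations within blocks therefore preserves its inner product with $\tilde g$. By convexity, it does not increase its norm or the expectation of $\varphi$. It follows that $\Phi(\tilde g)$ is attained at some $Jp$ with $\|p\|\le\rho$.

Finally, $\ip{\tilde g}{Jp}=\E[y\,(Jp)(z)]$ and $\ip gp=\E[y\,p(x)]$. Since $|y|\le1$ and $\varphi$ is $1$-Lipschitz, we conclude that $|\Phi(\tilde g)-\Phi(g)|\le2\rho\sqrt{2\omega}$. This is at most $\eta$ for large $k$. \qed

\section{Details of the Lower Bound}\label{app:lb}

We prove Theorem~\ref{thm:lb}. Let $N=\binom nd$, and suppose that a tester draws $m\le\sqrt N/10$ points $x^{(1)},\dots,x^{(m)}$.

\paragraph{The random PTF.} Let $v(x)\in\R^N$ be the vector $(x^S)_{|S|=d}$, scaled to unit length. In both spaces, $\mu$ is invariant under sign changes and permutations of the coordinates. Hence $\E[v(x)v(x)^\top]=I/N$.

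Given the points, the labels are the signs of a centered Gaussian vector with covariance $\Sigma_{ab}=v(x^{(a)})^\top v(x^{(b)})$. This matrix has unit diagonal, and $\E\,\Sigma_{ab}^2=1/N$ for $a\ne b$. Thus $\E\|\Sigma-I\|_F\le m/\sqrt N\le1/10$.

If $\|\Sigma-I\|_F\le1/2$, the eigenvalues $\lambda_a$ of $\Sigma$ are at least $1/2$. The Kullback--Leibler divergence of $\mathcal N(0,\Sigma)$ from $\mathcal N(0,I)$ is then
\[
\frac12\sum_a(\lambda_a-1-\ln\lambda_a)\le\frac12\|\Sigma-I\|_F^2 .
\]
By Pinsker's inequality, the total variation distance between these Gaussians is at most $2\|\Sigma-I\|_F$. The same bound is trivial when $\|\Sigma-I\|_F>1/2$. The labeled sample is therefore within total variation distance $1/5$ of a sample with independent uniform labels.

\paragraph{The random function.} The labels are independent and uniform unless two of the points have the same sign pattern. This has probability at most $m^22^{-n}=o(1)$.

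By the Sauer--Shelah lemma, there are $2^{O(n^{d+1})}$ degree-$d$ PTFs on $\cube$. By Hoeffding's inequality, each is within distance $\ve$ of $F$ with probability at most $\exp(-2(1/2-\ve)^22^n)$. So $F$ is $\ve$-far from all of them with probability $1-o(1)$.

In Gaussian space, condition on the absolute values $|x_1|,\dots,|x_n|$. The signs remain uniform, and every degree-$d$ PTF in $x$ becomes a degree-$d$ PTF in the signs. Hence $F(\sign x_1,\dots,\sign x_n)$ is $\ve$-far from all Gaussian PTFs whenever $F$ is $\ve$-far on the hypercube.

A correct tester accepts the first random function with probability at least $2/3$, and the second with probability at most $1/3+o(1)$. But the two labeled samples are within total variation distance $1/5+o(1)$. This is a contradiction for large $n$. \qed

\end{document}
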